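# The Choquet–Deny theorem for locally compact groups, and tail boundaries of aperiodic random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which compactly generated locally compact groups, and which pro-Lie groups, satisfy the Choquet–Deny theorem. One criterion on the conjugation action contains the known classifications for countable groups, for connected Lie groups, and for totally disconnected groups of polynomial growth. We also answer two questions about aperiodic random walks in the negative: the complete mixing problem, and the problem of strong convergence of iterated averages of unitary representations. In particular, the Rokhlin endomorphism of a fully supported random walk can be ergodic without being exact.

## 1. Introduction

Topological groups are locally compact and second countable, and their quotients are by closed normal subgroups. Lie groups may have countably many components, so countable discrete groups are Lie groups. A group is *pro-Lie* if it has arbitrarily small compact normal subgroups with Lie quotient.

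We write $G^0$ for the identity component, and $B(G)$ for the normal subgroup of elements with relatively compact conjugacy class. The group $G$ is *distal* if $e$ is not in the closure of any nontrivial conjugacy class.

Let $\mu$ be a probability measure on $G$, and let $G_\mu$ be the closed subgroup generated by its support. The measure is *adapted* if $G_\mu=G$. A function $h$ is *harmonic* if $h(x)=\int h(xy)\,d\mu(y)$, and $\mu$ is *Liouville* if all bounded continuous harmonic functions are constant.

Following [JR], we call $G$ *Choquet–Deny* if, for every $\mu$, all bounded continuous harmonic functions are constant on left cosets of $G_\mu$. Equivalently, every adapted measure on every closed subgroup is Liouville [JR, Lemma 4.1]. The property passes to closed subgroups and, by lifting measures, to quotients.

### The classification

The best previous results are as follows.

* A countable group is Choquet–Deny if and only if it has no nontrivial ICC quotient. Sufficiency is due to Jaworski [J1], and necessity to Frisch, Hartman, Tamuz and Vahidi Ferdowsi [FHTV].
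* A compactly generated totally disconnected group of polynomial growth is Choquet–Deny if and only if it is distal. This is due to Jaworski and Raja [JR], who also treat totally disconnected generalized $\overline{FC}$-groups and compactly generated metabelian ones.
* All adapted measures on a connected Lie group are Liouville if and only if $[G,G]\subset B(G)$. This is a recent theorem of Bénard and Frisch [BF].

Bénard and Frisch ask for a common conjugacy-dynamical criterion that recovers these three results. We give one, for a class of groups containing all three settings.

**Theorem A.** *Let $G$ be compactly generated or pro-Lie. Then $G$ is Choquet–Deny if and only if the following three conditions hold.*

* **(a)** *$B(Q)\neq\{e\}$ for every nontrivial quotient $Q$ of $G$.*
* **(b)** *$G$ is distal.*
* **(c)** *For each $g\in G$ there is $n\ge1$ such that $[g^n,x]\in B(G)$ for all $x\in G^0$.*

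*If $G$ is compactly generated, (a) may be replaced by "$G$ has polynomial growth".*

One ingredient holds without any structural assumption.

**Theorem B.** *If $G$ has a nontrivial quotient $Q$ with $B(Q)=\{e\}$, then $G$ carries a fully supported non-Liouville measure. Every compactly generated group that is not of polynomial growth has such a quotient.*

The measures constructed are in general singular, and we make no claim about spread-out measures. Section 7 shows that the hypothesis on $G$ in Theorem A cannot be dropped. It also settles a question in [JR]: there is a group that is not Choquet–Deny although all its adapted measures are Liouville.

### Tail boundaries

A probability preserving action $S$ of $G$ on a space $Y$ defines the *Rokhlin endomorphism*
$$\widetilde T((x_1,x_2,\dots),y)=((x_2,x_3,\dots),S_{x_1}y)$$
of $(G^{\mathbb N},\mu^{\mathbb N})\times Y$. Aaronson and Lemańczyk [AL] showed that $\widetilde T$ is ergodic when $\mu$ is adapted and $S$ is ergodic, so that the Poisson boundary is weakly mixing. They deduced exactness when the walk is *steady*, meaning that its tail and Poisson boundaries coincide.

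The natural replacement for steadiness is *strict aperiodicity*: $\mu$ is not carried by a coset of a proper closed normal subgroup. Fully supported measures are adapted and strictly aperiodic. Two questions about such measures go back to [DL, LW] and, to my knowledge, have remained open.

The first is the *complete mixing problem* (see also [GJR]). If $\mu$ is Liouville and strictly aperiodic, is its tail boundary trivial? Equivalently, does $\|f*\mu^n\|_1\to0$ for every $f\in L^1(G)$ of integral zero? A weak mixing version holds for nilpotent groups [LW].

**Theorem C.** *On the four-dimensional simply connected three-step nilpotent Lie group there is a fully supported measure with trivial Poisson boundary and nontrivial tail boundary.*

The second question is whether $\pi(\mu)^n$ converges strongly for every unitary representation $\pi$, when $\mu$ is adapted and strictly aperiodic. Weak convergence always holds [LW]. Strong convergence is known for spread-out measures, Liouville measures, SIN groups, solvable Lie groups and connected algebraic groups, among other cases [J2].

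**Theorem D.** *There are a totally disconnected group $G$, a fully supported $\mu$, and an irreducible unitary representation $\pi$ such that $\pi(\mu)^n$ does not converge strongly. Moreover, $G$ has a weakly mixing probability preserving action whose Rokhlin endomorphism is ergodic but not exact. The tail boundary of $\mu$ is not weakly mixing.*

## 2. Quoted results

**(F1)** A compactly generated group of polynomial growth has a maximal compact normal subgroup. The quotient by it is a closed cocompact subgroup of a group $N\rtimes K$, where $N$ is a simply connected nilpotent Lie group and $K$ is a compact group acting faithfully on $N$ [Lo].

**(F2)** If $G$ has no nontrivial compact normal subgroup, then $B(G)$ is closed and is isomorphic to the product of a vector group and a discrete torsion-free abelian group (Wu and Yu; see [Co, Proposition 2.4]).

**(F3)** In a Choquet–Deny group every inner automorphism is distal [JRW, RS1]. A group with the latter property is distal if it is pro-Lie, or if it is compactly generated of polynomial growth [RS2, §3].

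**(F4)** A Lie group is distal if all eigenvalues of all $\operatorname{Ad}(g)$ have modulus one (Conze–Guivarc'h and Abels; see [Ab]).

**(F5)** Countable groups without nontrivial ICC quotients are called *FC-hypercentral*. This class is closed under subgroups and quotients, and its finitely generated members are the finitely generated virtually nilpotent groups (Duguid and McLain; see [FHTV]). Its members are Choquet–Deny [J1].

We also use Gromov's polynomial growth theorem and three classical facts. Torsion subgroups of $GL_n(\mathbb R)$ are locally finite (Schur). Closed subgroups of connected solvable Lie groups are compactly generated (Mostow). Factors of compact distal flows are distal.

## 3. Constructing harmonic functions

A *simple product* of a tuple $(x_1,\dots,x_N)$ is a product $x_{i_1}\cdots x_{i_m}$ with distinct indices, possibly empty. Let $\Sigma\subset G$ be closed and nonempty. Call the tuple *switchable in $\Sigma$* if there are $r_n\in\Sigma$, with $r_n\to\infty$, such that for any two simple products $b,b'$ the sequence $r_nbb'^{-1}r_n^{-1}$ tends either to $e$ or to $\infty$.

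The next proposition puts the record argument of [FHTV] and the simultaneous escape idea of [BF] in a form that applies to any locally compact group.

**Proposition 1.** *Suppose that the tuples switchable in $\Sigma$ are dense in $\Sigma^N$ for every $N\geq 1$. For each $g\ne e$ there are a measure $\mu$ with support $\Sigma$ and a bounded continuous harmonic function $h$ with $h(g)\ne h(e)$.*

*Proof.* Fix a proper, compatible, right-invariant metric $d$, and put $\delta=d(e,g)/2$.

**Step 1: random letters.** A *letter* has a level $k\ge1$, a type (ordinary or filler), and a label in $[0,1)$. A random letter has level at least $k$ with probability $20/(k+19)$. Given its level $k$, it is a filler with probability $2^{-k}/20$. Its label is uniform and independent of level and type.

In an i.i.d. sequence of letters, let $T_k$ be the position of the first letter of level greater than $k$. Choose $L_k$ with $\mathbb P(T_k>L_k)<2^{-k}/20$. Choose successively finer finite interval partitions $\mathcal P_k$ of $[0,1)$ so that the first $L_k$ labels lie in distinct cells with probability at least $1-2^{-k}/20$.

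Call a sequence *good* if, for every $k\ge1$:

1. $T_k\le L_k$, and the first $L_k$ labels lie in distinct cells of $\mathcal P_k$;
2. before position $T_k$ there is at most one letter of level $k$, and any such letter is ordinary.

Two letters of level $k$ occur before $T_k$ with probability $(k+20)^{-2}$. These probabilities sum to at most $1/20$. Hence a sequence is good with probability at least $4/5$.

Let $\mathcal W_k$ be the set of initial segments of length less than $T_k$ of good sequences. These sets increase, and $\mathcal W_0$ contains only the empty word. Each word in $\mathcal W_k\setminus\mathcal W_{k-1}$ has the form
$$\alpha\,\ell\,\beta. \tag{1}$$
Here $\alpha\in\mathcal W_{k-1}$, the letter $\ell$ is ordinary of level $k$, and $\beta$ consists of letters of level less than $k$ with labels in distinct cells of $\mathcal P_k$.

**Step 2: assigning group elements.** Choose $s_k\in\Sigma$ such that every tail of $(s_k)$ is dense in $\Sigma$. We construct maps $\phi_k$ from letters of level at most $k$ to $\Sigma$, depending on the label only through its $\mathcal P_k$-cell. Extended multiplicatively to words, they will satisfy
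$$d(\phi_k(w),g\phi_k(w'))>\delta\qquad(w,w'\in\mathcal W_k). \tag{2}$$
This is a finite set of strict inequalities, and it holds for $k=0$.

Regard $\phi_{k-1}$ as a finite tuple indexed by level, type and $\mathcal P_k$-cell. Move each entry by less than $2^{-k}$ to obtain a switchable tuple $\psi$, so little that (2) holds for $\psi$ on $\mathcal W_{k-1}$. Let $(r_n)$ be its switching sequence. For $k=1$ the tuple is empty, and any sequence in $\Sigma$ tending to infinity will do.

Define $\phi_k$ to be $\psi$ on lower levels, $s_k$ on fillers of level $k$, and $r=r_n$ on ordinary letters of level $k$. Let $a,a'\in\psi(\mathcal W_{k-1})$, and let $b,b'$ be simple products of $\psi$. As $n\to\infty$, both $d(arb,ga')$ and $d(a,ga'rb')$ tend to infinity. Also
$$d(arb,ga'rb')=d(a\,rbb'^{-1}r^{-1},\,ga')$$
tends either to infinity or to $d(a,ga')>\delta$. By (1), a large choice of $n$ gives (2).

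**Step 3: the limit.** The maps $\phi_k$ converge to a Borel map $\phi$ from letters to $\Sigma$. Let $\mu$ be the law of the image of a random letter. Fillers of level $k$ are mapped within $2^{-k}$ of $s_k$, so $\operatorname{supp}\mu=\Sigma$.

By (2), the set $A=\bigcup_k\phi(\mathcal W_k)$ satisfies $d(A,gA)\ge\delta$. With probability at least $4/5$, the right $\mu$-random walk $W_n$ stays in $A$ forever. Put
$$f(x)=\min\{1,d(x,A)/\delta\},\qquad h(x)=\mathbb E\limsup_n f(xW_n).$$
Then $h$ is harmonic, and it is Lipschitz because $d$ is right-invariant. Finally, $h(e)\le1/5$ and $h(g)\ge4/5$. ∎

## 4. Proof of Theorem B

Suppose $Q\ne\{e\}$ and $B(Q)=\{e\}$. Let $F\subset Q$ be finite and contain a nontrivial element. The group $Q$ acts by conjugation on the compact metrizable space $(Q\cup\{\infty\})^F$. The orbit closure of $(f)_{f\in F}$ contains a minimal set. Choose a point $\lim_n(r_nfr_n^{-1})_{f\in F}$ of this minimal set.

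Each coordinate of this point lies in a minimal subset of $Q\cup\{\infty\}$. Such a subset is either $\{\infty\}$ or a compact invariant subset of $Q$, and in the latter case it is $\{e\}$. So every coordinate is $e$ or $\infty$. Since $F\neq\{e\}$, no subsequence of $(r_n)$ converges in $Q$.

Thus every tuple is switchable in $Q$, and Proposition 1 gives a fully supported non-Liouville measure on $Q$. If $Q=G/N$, lift this measure by a Borel section and convolve with a fully supported measure on $N$. The result is fully supported and non-Liouville on $G$. This proves the first assertion.

For the second, let $S$ be a compact symmetric generating neighbourhood of $e$ in $G$.

**Lemma 2.** *If $G/N$ has polynomial growth, there are $R\ge3$ and $q$ such that every element of $N\cap S^n$ is a product of $O(n^q)$ conjugates of elements of $N\cap S^R$.*

*Proof.* By (F1), $G/N$ is quasi-isometric to a simply connected nilpotent Lie group. It is therefore compactly presented, with polynomially bounded Dehn function ([Gr, §5]; see [CT, §2] for quasi-isometry invariance). Take a presentation on the image $\bar S$ of $S$, with relators of length at most $R$, and take a set-theoretic section $\bar S\to S$.

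In a word of length $n$ representing an element of $N$, replace each letter by the chosen lift of its image. This costs $n$ conjugates of elements of $N\cap S^2$. The new word is a product of polynomially many conjugates of lifted relators. ∎

Now assume $G$ does not have polynomial growth. Consider the closed normal subgroups whose quotient does not have polynomial growth. Let $(N_i)$ be a chain of them, and put $N=\overline{\bigcup N_i}$.

Suppose $G/N$ has polynomial growth, and take $R$ from Lemma 2. By compactness, $N\cap S^R\subset SN_i$ for some $i$. In $G/N_i$ we then have $\bar N\cap\bar S^R=\bar N\cap\bar S$. Since $R\ge3$, this compact symmetric set is closed under products and under conjugation by $\bar S$, so it is a normal subgroup. By Lemma 2 it equals $\bar N$. Hence $G/N_i$ has polynomial growth, a contradiction.

By Zorn's lemma, we may pass to a quotient and assume that every proper quotient of $G$ has polynomial growth, while $G$ does not. Then $G$ has no nontrivial compact normal subgroup. We show that $B(G)=\{e\}$.

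Otherwise, let $A$ be the closed subgroup generated by a nontrivial relatively compact conjugacy class. It is compactly generated, so $A\cong\mathbb R^a\times\mathbb Z^b$ by (F2). Conjugation extends to a linear action on $\mathbb R^{a+b}$ with bounded orbits, which therefore preserves a norm.

By Lemma 2, elements of $A\cap S^{2n}$ have norm $O(n^q)$. The quotient formula for Haar measures gives
$$m_G(S^n)\le m_{G/A}(\bar S^n)\,m_A(A\cap S^{2n}).$$
Both factors grow polynomially, a contradiction. ∎

## 5. Necessity in Theorem A

Condition (c) is unchanged on dividing by a compact normal subgroup $C$. Indeed, $G^0$ maps onto $(G/C)^0$, and $B(G)$ is the preimage of $B(G/C)$. Put
$$G_1=\{g\in G:[g,x]\in B(G)\text{ for all }x\in G^0\}.$$

**Proposition 3.** *If $G$ is compactly generated and Choquet–Deny, then $G_1$ has finite index.*

*Proof.* By Theorem B and (F1), we may assume that $G$ is closed and cocompact in $N\rtimes K$. Put $B=G\cap Z(N)$. The action on $Z(N)$ factors through $K$, so $B\subset B(G)$.

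**Escape.** Let $F\subset G\setminus B$ be finite and nonempty. An element of $N\rtimes K$ that acts trivially on $\operatorname{Lie}N$ lies in $Z(N)$, because $K$ acts faithfully and contains no nontrivial unipotent. So there is $X\in\operatorname{Lie}N$ with $\operatorname{Ad}(f)X\ne X$ for all $f\in F$.

For each such $f$, the map $t\mapsto\exp(tX)\exp(-t\operatorname{Ad}(f)X)$ is a nonconstant polynomial in exponential coordinates. Hence $\exp(nX)f\exp(-nX)\to\infty$.

If $H\le G$ is open of finite index, write $\exp(nX)=q_nr_n$ with $(q_n)$ relatively compact and $r_n\in H$. Then
$$r_n\to\infty,\qquad r_nfr_n^{-1}\to\infty\quad(f\in F). \tag{3}$$
In particular $B=B(G)$.

**Choice of $\Sigma$.** Let $M$ be the image of $G^0$ in $G/B$, so that $G_1$ is the kernel of the action on $M$. Suppose $G_1$ has infinite index. Then $M\ne\{e\}$.

If $M$ is nonabelian, take $\Sigma=G$.

If $M$ is abelian, then $G^0\subset G_1$, and $G/G_1$ is infinite, finitely generated and virtually nilpotent. So there are a finite-index subgroup $H\supset G_1$ and an epimorphism $\chi:H\to\mathbb Z$ vanishing on $G_1$. Put $\Sigma_\pm=\{x\in H:\pm\chi(x)\ge1\}$.

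By passing to a subsequence and multiplying on the left by a fixed element, we can take the sequence in (3) inside $\Sigma_+$ or inside $\Sigma_-$. One sign works for every $F$: if $F_+$ failed for one sign and $F_-$ for the other, their union would fail for both. Replacing $\chi$ by $-\chi$ if necessary, take $\Sigma=\Sigma_+$ for that sign.

**Generic simple products are distinct modulo $B$.** Let $I\ne J$ be two repetition-free sequences of indices. Their products define analytic maps $\Sigma^m\to G/B$. We claim that these maps agree only on a nowhere dense closed set.

Otherwise they agree on a whole component $\prod_iG^0\gamma_i$. Write $x_i=\xi_i\gamma_i$. Let $p_i$ and $p_i'$ be the products of the $\gamma$'s preceding $i$ in $I$ and in $J$ respectively. Setting all $\xi_i=e$ shows that the full products of the $\gamma$'s agree modulo $B$. Thus
$$\prod_{i\in I}p_i\xi_ip_i^{-1}=\prod_{i\in J}p_i'\xi_ip_i'^{-1}\qquad\text{for all }\xi_i\in M.$$

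Letting one variable be nontrivial shows that $I$ and $J$ contain the same indices, and that $p_i^{-1}p_i'\in G_1$. So some $i$ precedes some $j$ in $I$ and follows it in $J$. Letting only these two variables be nontrivial shows that $M$ is abelian. But then $\chi(p_i)<\chi(p_j)$ and $\chi(p_i')>\chi(p_j')$, although $\chi$ vanishes on $G_1$. This contradiction proves the claim.

By the claim and (3), switchable tuples are dense. Proposition 1, applied with $e\neq g\in\Sigma$, shows that $G$ is not Choquet–Deny. ∎

Call a Lie group *reduced* if $G^0$ has no nontrivial compact normal subgroup. Every Lie group becomes reduced on dividing by the maximal compact normal subgroup of $G^0$. For reduced $G$, put $B_0=B(G)\cap G^0$, and let $V$ be its identity component. By connectedness, $G_1$ is the kernel of the action on $G^0/V$.

**Lemma 4.** *Let $G$ be a reduced Lie group, and let $H_1\subset H_2\subset\cdots$ be compactly generated open subgroups with union $G$.*

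1. *$B_0$ is closed, and $B_0=B(H_n)\cap G^0$ for large $n$. The group $V$ is a vector group, on which $G$ acts through a relatively compact linear group.*
2. *If (c) holds, then $G_1$ is open and $G/G_1$ is locally finite. Every element of $G^0$ that centralizes $G_1$ lies in $B_0$.*

*Proof.* Discrete normal subgroups of connected Lie groups are finitely generated. So (F2) gives $A:=B(G^0)\cong\mathbb R^a\times\mathbb Z^b$, and $G$ acts linearly on $\mathbb R^{a+b}\supset A$.

Let $E_n$ be the subspace of vectors with bounded $H_n$-orbit. Then $B(H_n)\cap G^0=A\cap E_n$. The $E_n$ decrease, so they stabilize at a $G$-invariant subspace $E$. The spaces of $H_n$-invariant quadratic forms on $E$ also stabilize, and each contains a positive definite form. So $G$ preserves such a form, and $B_0=A\cap E$. This proves (1).

Under (c), $G/G_1$ is a torsion Lie group, hence discrete. It embeds in $GL(\operatorname{Lie}(G^0/V))$, so it is locally finite. An element centralizing $G_1$ therefore has a finite orbit under each $H_n$. Now apply (1). ∎

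*Proof of necessity.* Theorem B gives (a), and it gives polynomial growth in the compactly generated case. Then (F3) gives (b).

Proposition 3 gives (c) for compactly generated groups. For a pro-Lie group, divide by a compact normal subgroup to obtain a reduced Lie group. Then apply Proposition 3 to the groups $H_n$ and use Lemma 4(1). ∎

## 6. Sufficiency in Theorem A

We use the method of periods of Azencott, Guivarc'h and Raugi; see [BF, §3].

By left convolution, it suffices to consider real bounded harmonic functions $h$ for which $\sup_x|h(ux)-h(x)|\to0$ as $u\to e$. Put $(g\cdot h)(x)=h(xg)$. The closure $Y$ of $G\cdot h$, for uniform convergence on compact sets, is a compact metrizable $G$-space.

Let $W_n=X_1\cdots X_n$ be the random walk. By martingale convergence, $W_n\cdot h$ converges almost surely to some $h_\infty\in Y$, and $h=\mathbb E h_\infty$. The law $\nu$ of $h_\infty$ is $\mu$-stationary. Since $W_n\nu$ is the conditional law of $h_\infty$ given $X_1,\dots,X_n$, we have $W_n\nu\to\delta_{h_\infty}$ almost surely.

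Set
$$D=\{u\in G:W_nu\cdot h\to h_\infty\text{ almost surely}\}.$$
Orthogonality of martingale increments gives
$$\sum_n\mathbb E\int|h(xW_nu)-h(xW_n)|^2\,d\mu^m(u)\le m\|h\|_\infty^2.$$
Using a countable dense set of $x$, we obtain $\mu^m(D)=1$ for all $m\ge0$.

Finally, let $N_h$ be the kernel of the action on $Y$. The function $h$ descends to $G/N_h$.

The first lemma is close to [JR, §4].

**Lemma 5.** *Let $G$ be distal, $\mu$ adapted, and $C$ a compact normal subgroup. If the image of $\mu$ on $G/C$ is Liouville, then so is $\mu$.*

*Proof.* For a $C$-invariant continuous function $\Phi$ on $Y$, the harmonic function $g\mapsto\int\Phi(gy)\,d\nu(y)$ descends to $G/C$ and is constant. So $\Phi(h_\infty)$ is almost surely constant. Such functions separate $C$-orbits, so $\nu$ is carried by one orbit $Cy$.

By stationarity and adaptedness this orbit is $G$-invariant. Thus $G=CG_y$, where $G_y$ is the stabilizer of $y$. The action of $G_y$ on $Cy$ is a factor of its conjugation action on $C$, so it is distal. Since $C$ is compact, $G$ also acts distally on $Cy$.

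On the other hand, $W_n\nu\to\delta_{h_\infty}$ implies, by Fatou's lemma, that $\nu\otimes\nu$-almost every pair is proximal. So $\nu$ is a point mass. That point is $G$-fixed, hence a constant function, and it equals $h$. ∎

**Lemma 6.** *Let $G$ be a reduced Lie group and $\mu$ adapted. If $u,v\in D$ and $c=uv^{-1}\in V$, then $c\in N_h$.*

*Proof.* We have $W_nu\cdot h=(W_ncW_n^{-1})\cdot(W_nv\cdot h)$. So every limit point of $W_ncW_n^{-1}$ fixes $h_\infty$.

An adapted walk on a compact group almost surely visits every nonempty open set infinitely often. By Lemma 4(1), every conjugate of $c$ is therefore such a limit point. Taking expectations, every conjugate of $c$ fixes $h$. ∎

**Lemma 7.** *Let $P$ be a submonoid of a group, and let $N$ be a normal subgroup. If the image of $P$ modulo $N$ is a group, then $\langle P\cap N\rangle=\langle P\rangle\cap N$.*

*Proof.* Put $J=\langle P\cap N\rangle$. For $s\in P$, choose $s'\in P$ with $ss',s's\in N$. For $w\in P\cap N$,
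$$sws^{-1}=(sws')(ss')^{-1},\qquad s^{-1}ws=(s's)^{-1}(s'ws).$$
So $J$ is normal in $\langle P\rangle$. Since $s^{-1}\in s'J$, we get $\langle P\rangle=PJ$, and the claim follows. ∎

Let $\mathcal C$ be the class of Lie groups $G$ such that (c) holds, $G/G^0$ is FC-hypercentral, and all eigenvalues of $\operatorname{Ad}(G)$ have modulus one. This class is closed under quotients, and its members are distal by (F4).

**Proposition 8.** *Every adapted measure on a group in $\mathcal C$ is Liouville.*

*Proof.* Take a counterexample $(G,\mu)$ of minimal dimension. By Lemma 5 we may assume that $G$ is reduced. Let $h$ be a nonconstant harmonic function as above.

Suppose $N=N_h\cap V$ is nontrivial, and let $V'$ be its linear span. The image of $\mu$ on $G/N$ is non-Liouville, and $V'/N$ is compact. By Lemma 5 the image on $G/V'$ is non-Liouville, contrary to minimality. So $N_h\cap V=\{e\}$, and Lemma 6 gives:
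$$\text{the map }D\to G/V\text{ is injective.} \tag{4}$$

**The measure $\mu$ is purely atomic.** Let $S=\operatorname{supp}\mu$, and let $S^*$ be the monoid it generates. Consider the open set of triples $(x,x',w)$ such that $\xi=x'x^{-1}\in G^0$ and $xw\in G_1$. On this set,
$$(xwx')(x'wx)^{-1}=[xw,\xi]\in V.$$
For $\mu\otimes\mu\otimes\mu^m$-almost every triple, both $xwx'$ and $x'wx$ lie in $D$. By (4) and continuity, $[xw,\xi]=e$ for every triple in the open set with $x,x'\in S$ and $w\in S^*$.

Fix $x,x'\in S$ in the same component of $G$, and choose $j\geq 1$ with $x^j\in G_1$. For $w_0\in S^*\cap G_1$, take $w=x^{j-1}$ and then $w=x^{j-1}w_0$. This shows that $\xi$ commutes with $w_0$.

Since $G/G_1$ is torsion and $G_1$ is open, Lemma 7 shows that $S^*\cap G_1$ generates a dense subgroup of $G_1$. So $\xi\in B_0$ by Lemma 4(2). Hence $S$ lies in countably many cosets of $V$. By (4), $\mu$ is purely atomic.

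**The group $G$ is discrete.** Let $P$ be the monoid generated by the atoms. Then $P\subset D$, so $P$ embeds in $G/V$.

Every finitely generated subgroup of $G/V$ is virtually nilpotent. Indeed, a finite-index subgroup of it lies in $G_1/V$, which is a central extension of the FC-hypercentral group $G_1/G^0$.

So for $a,b\in P$, two distinct words of equal length in $a,b$ have the same value. Cancelling their common prefix gives $aP\cap bP\ne\emptyset$. Therefore $\Gamma=PP^{-1}$ is a group. It is dense in $G$, and $\Gamma\cap V=\{e\}$ by (4).

It follows that $\Gamma\cap G_1$ commutes with $\Gamma\cap G^0$. By density, $G_1$ centralizes $G^0$, so $G^0=V$ by Lemma 4(2). The dense group $\Gamma$ meets this open subgroup trivially, so $G^0=\{e\}$.

Thus $G$ is a countable FC-hypercentral group with a non-Liouville adapted measure, contradicting (F5). ∎

*Proof of sufficiency.* Under either version of (a), there is a compact normal subgroup $C$ such that $L=G/C$ is a reduced Lie group with $L/L^0$ FC-hypercentral. This is immediate for pro-Lie groups. For compactly generated groups it follows from Theorem B, (F1) and Gromov's theorem.

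Closed subgroups of $G$ are distal. By Lemma 5 and Proposition 8, it therefore suffices to show that every closed subgroup $H\le L$ belongs to $\mathcal C$. Let $V$ and $L_1$ be the subgroups of $L$ defined in Section 5.

Condition (c) passes to $H$. So does the eigenvalue condition, which holds in $L$ because $L$ acts boundedly on $V$ and by elements of finite order on $L^0/V$.

It remains to find a nontrivial finite conjugacy class in any nontrivial discrete quotient $Q$ of $H$. There are three cases.

* If $H\cap V$ has nontrivial image, any nontrivial element of that image will do.
* Suppose $H\cap V$ has trivial image but $H\cap L^0$ has nontrivial image $A$. Since $L^0$ is metabelian, Mostow's theorem shows that $A$ is finitely generated. It is abelian and is centralized by $H\cap L_1$. So $H$ acts on $A$ through a torsion subgroup of $\operatorname{Aut}(A)$. This subgroup is finite, because $\operatorname{Aut}(A)$ is virtually torsion-free.
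* Otherwise $Q$ is a subquotient of $L/L^0$, and (F5) applies.

This completes the proof of Theorem A. ∎

For discrete groups, (b) and (c) are automatic. For connected Lie groups, (c) is equivalent to $[G,G]\subset B(G)$ by Lemma 4(2). For totally disconnected groups, (c) is automatic, and [JR, Theorem 2.9] gives the following form of the result.

**Corollary.** *A compactly generated totally disconnected group is Choquet–Deny if and only if it has arbitrarily small compact open normal subgroups with virtually nilpotent quotient.*

## 7. Two examples

**Adapted measures do not detect the Choquet–Deny property.** Let $H=\mathbb R^2\times Z$ be the Heisenberg group, with centre $Z\cong\mathbb R$. The infinite dihedral group
$$\Delta=\left\{\begin{pmatrix}1&n\\0&\pm1\end{pmatrix}:n\in\mathbb Z\right\}$$
acts on $H$ by $A(v,t)=(Av,(\det A)t)$. Put $G=H\rtimes\Delta$.

Here $B(G)\cap G^0=Z$, so (c) fails and $G$ is not Choquet–Deny. On the other hand, $G/\langle z\rangle$ satisfies (a)–(c) for each $e\ne z\in Z$. It is virtually nilpotent, and the commutators $[g^2,x]$, for $x\in H$, lie in $\mathbb Re_1\times Z$ and have bounded classes modulo $z$.

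Let $\mu$ be adapted on $G$, and let $h$ be as in Section 6. A submonoid generating $\Delta$ contains a reflection, and so is a group. By Lemma 7, the monoid generated by $\operatorname{supp}\mu$ contains noncommuting elements $u,v\in H$. After a small perturbation, we may assume that $uv,vu\in D$.

By Lemma 6, $h$ descends to $G/\langle[u,v]\rangle$, so it is constant. Thus every adapted measure on $G$ is Liouville.

**The hypothesis in Theorem A is needed.** A three-step unipotent group $G$ over $\mathbb Q_p$ satisfies (a)–(c). Since $G/Z(G)$ is nonabelian, distinct repetition-free words define distinct polynomial maps into it. So on a dense set of tuples, distinct simple products are distinct modulo the centre.

As in Proposition 3, conjugation by $\exp(tX)$, for suitable $X$ and $|t|_p\to\infty$, sends any given finite set of noncentral elements to infinity. By Proposition 1, $G$ is not Choquet–Deny.

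## 8. Tail boundaries

### Proof of Theorem C

Let $G$ be the group in the statement. Its centre is $Z\cong\mathbb R$, and $G/Z$ is the Heisenberg group. Fix $e\ne z\in Z$. The group $G/\langle z\rangle$ is Choquet–Deny by Theorem A.

The nonabelian case in the proof of Proposition 3 gives a fully supported non-Liouville measure $\mu_0$ on $G$. (For adapted measures, both of these facts are in [BF].) Put
$$\mu=\tfrac12(\delta_e+\mu_0),\qquad\lambda=\delta_z*\mu.$$
The binomial expansion gives $\|\mu^{n+1}-\mu^n\|\to0$ in total variation.

If $h$ is bounded, continuous and $\lambda$-harmonic, then
$$h(x)=\int h(z^{n+1}xy)\,d\mu^{n+1}(y),\qquad h(zx)=\int h(z^{n+1}xy)\,d\mu^n(y).$$
Letting $n\to\infty$ gives $h(zx)=h(x)$. So $h$ descends to $G/\langle z\rangle$ and is constant. Thus the fully supported measure $\lambda$ is Liouville.

Now take a nonconstant bounded continuous $\mu$-harmonic function $h_0$. Choose $f\in L^1(G)$ with $\int f=0$ and $\int fh_0\ne0$. Since $z$ is central,
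$$\|f*\lambda^n\|_1=\|f*\mu^n\|_1\ge\frac{|\int fh_0|}{\|h_0\|_\infty}>0$$
for all $n$. So the tail boundary of $\lambda$ is nontrivial. ∎

### Proof of Theorem D

**The group.** Let $\mathcal H=\bigoplus_{m\ge1}\mathcal H_m$ be a real Hilbert space, where $\mathcal H_m$ has orthonormal basis $e^m_n$, $n\in\mathbb Z/4^{m+1}\mathbb Z$. The compact group $K=\prod_m\mathbb Z/4^{m+1}\mathbb Z$ acts by shifting the basis of each block. Let $a\in K$ be given by $ae^m_n=e^m_{n+1}$.

Let $\Gamma$ be the countable group of orthogonal operators that have algebraic matrix entries and are the identity on all but finitely many blocks. Then $K$ normalizes $\Gamma$, and each element of $\Gamma$ centralizes an open subgroup of $K$.

Hence $G=\Gamma K$ has a group topology in which $K$ is compact and open. This topology is second countable and totally disconnected, and $\Gamma$ is dense in it.

The natural representation $\pi$ on $\mathcal H$ is continuous. Its complexification is irreducible, because $\Gamma$ contains all single-coordinate sign changes and all transpositions of basis vectors.

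**A moving vector.** Put
$$t_1=0,\qquad t_{m+1}=t_m+4^m,\qquad p_m=2^{-m-1},\qquad\varphi_m=2^{-m}\pi.$$
Then $\theta_m:=p_m\varphi_m$ satisfies $4^m\theta_m=\pi/2$. For $t_m\le n\le t_{m+1}$, define
$$v_n=\cos((n-t_m)\theta_m)\,e^m_n+\sin((n-t_m)\theta_m)\,e^{m+1}_n.$$
The definitions agree at the endpoints. The unit vectors $v_n$ tend weakly to zero.

For $t_m<n\le t_{m+1}$, let $\Pi_n$ be the oriented plane spanned by $e^m_n,e^{m+1}_n$. All these planes are mutually orthogonal, since those meeting $\mathcal H_m$ use fewer than $4^{m+1}$ consecutive indices.

Let $\gamma_m\in\Gamma$ rotate each $\Pi_n$ with $t_m<n\le t_{m+1}$ by the angle $\varphi_m$, and fix the orthogonal complement of these planes. Put
$$\mu_0=\tfrac12\delta_a+\sum_mp_m\delta_{\gamma_ma}.$$

For $t_m\le n<t_{m+1}$, both $av_n$ and $v_{n+1}$ lie in $\Pi_{n+1}$. Identifying this plane with $\mathbb C$ gives
$$\|\pi(\mu_0)v_n-v_{n+1}\|=\left|1-p_m+p_me^{i\varphi_m}-e^{ip_m\varphi_m}\right|\le p_m\varphi_m^2,$$
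because the linear terms cancel. Since $\sum_m4^mp_m\varphi_m^2<\infty$, these errors are summable in $n$.

**Full support.** Enumerate $\Gamma$ as $(\eta_j)$. The sum $c_j=\sum_n\|\eta_jav_n-av_n\|$ has finitely many nonzero terms. Choose $q_j>0$ with $\sum q_j\le1/2$ and $\sum q_jc_j<\infty$, and set
$$\mu=\mu_0+\sum_jq_j(\delta_{\eta_ja}-\delta_a).$$
This probability measure has full support, and $\sum_n\|\pi(\mu)v_n-v_{n+1}\|<\infty$.

Since $\pi(\mu)$ is a contraction, there is $n$ such that
$$\|\pi(\mu)^kv_n-v_{n+k}\|\le\tfrac12\qquad\text{for all }k.$$
Thus $\langle\pi(\mu)^kv_n,v_{n+k}\rangle\ge1/2$ for all $k$, while $v_{n+k}\to0$ weakly. So $\pi(\mu)^kv_n$ does not converge in norm.

**The endomorphism.** Let $S$ be the Gaussian action associated with $\pi$. It is weakly mixing, because $\pi$ has no nonzero finite-dimensional subrepresentation. Its Rokhlin endomorphism $\widetilde T$ is ergodic by [AL, Proposition 4.3].

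On functions of $y$ alone, the transfer operator of $\widetilde T$ is $F\mapsto\int F\circ S_g^{-1}\,d\mu(g)$. On the first Gaussian chaos this operator is $\pi(\mu)$. Exactness would force $\|\pi(\mu)^kv_n\|\to0$ by reverse martingale convergence, which we have excluded.

So $\widetilde T$ is not exact. By [AL, Corollary 2.2], the product of the tail boundary with $S$ is not ergodic. ∎
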